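\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\PP}{\mathrm{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}

\begin{document}
\title{Breakdown of the Obukhov--Corrsin Scaling in the Advection-Diffusion Problem with a Small Parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a scalar transported by an arbitrary incompressible velocity field, in the limit of small diffusivity. The theory of Obukhov and Corrsin predicts that the dissipation stays positive, while the increments of the velocity and of the scalar behave as $r^\alpha$ and $r^\beta$ with $\alpha+2\beta=1$. We prove that the dissipation vanishes if this scaling holds in H\"older norms, or for structure functions of one sufficiently high order. This settles the critical H\"older case of the theory and shows that anomalous dissipation forces intermittency. If the dissipation persists and the local oscillations obey the predicted scaling at the third order, then the scaling is violated by a power of $r$ at every higher order. The latter result is obtained by accumulating a fixed gain over the scales of the self-similar range. Active scalars are discussed in the last section.
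\end{abstract}

\section{Introduction}\label{intro}

Let $\T^d$, $d\ge2$, be the unit torus, and let $Q=(0,T)\times\T^d$. Functions on the torus are identified with periodic functions on $\mathbb{R}^d$. Consider the problem
\begin{equation}\label{ade}
\partial_t\theta^\kappa+u^\kappa\cdot\nabla\theta^\kappa=\kappa\Delta\theta^\kappa+f,\qquad\theta^\kappa(0,\cdot)=\theta_0,
\end{equation}
where $\kappa>0$ is a small parameter. Our standing assumptions are:

(a) $u^\kappa\in L^1(Q)$ and $\dv u^\kappa=0$;

(b) $\theta_0$ and $f$ are bounded and do not depend on $\kappa$;

(c) $\theta^\kappa$ is a weak solution, weakly continuous in time, that satisfies the maximum principle $|\theta^\kappa|\le\|\theta_0\|_\infty+T\|f\|_\infty$ and the energy inequality
\begin{equation}\label{energy}
\|\theta^\kappa(T)\|_2^2+2\kappa\int_Q|\nabla\theta^\kappa|^2\le\|\theta_0\|_2^2+2\int_Qf\theta^\kappa.
\end{equation}
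No equation is imposed on $u^\kappa$. It may solve the Navier--Stokes system, and it may depend on $\theta^\kappa$. The dissipation is called anomalous if $\kappa\int_Q|\nabla\theta^\kappa|^2$ does not tend to zero as $\kappa\downarrow0$.

For a scalar or vector function $w$ on $Q$, define the structure function of order $p$, normalized by the $p$-th root, as
\[
S_p(w,r)=\sup_{|h|\le r}\|w(t,x+h)-w(t,x)\|_{L^p(Q)}.
\]
Throughout the paper,
\[
0<\alpha<1,\qquad\alpha+2\beta=1.
\]
In the picture proposed by Obukhov \cite{Ob} and Corrsin \cite{Co}, the dissipation is anomalous and the fields are statistically self-similar in the range $\kappa^{1/(1+\alpha)}\ll r\ll1$. Thus $S_p(u^\kappa,r)\sim r^\alpha$ and $S_p(\theta^\kappa,r)\sim r^\beta$ for all $p$. Kolmogorov's scaling corresponds to $\alpha=\beta=1/3$. Experiments show deviations from this law for large $p$, known as intermittency (see \cite{War}). We address the question whether such deviations are a feature of particular flows or a consequence of equation (\ref{ade}) alone. We prove that they are a consequence of the equation.

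The reason can be seen from the probabilistic representation of the solution. Drop the index $\kappa$ and reverse the time:
\[
v(s,x)=-u(T-s,x),\qquad\vartheta(s,x)=\theta(T-s,x),\qquad\tilde f(s,x)=f(T-s,x).
\]
Let $W$ be a Wiener process in $\mathbb{R}^d$, and define
\begin{equation}\label{sde}
dX_s=v(s,X_s)ds+\sqrt{2\kappa}\,dW_s,\qquad M_s=\vartheta(s,X_s)+\int_0^s\tilde f(s',X_{s'})ds'.
\end{equation}
For a classical solution, $M$ is a martingale. Its quadratic variation over a time interval $I$ is
\[
A(I)=2\kappa\int_I|\nabla\vartheta|^2(s,X_s)ds,
\]
the dissipation along the trajectory. If $u\in C^\alpha$ and $\kappa$ is negligible, trajectories that start at one point spread over a distance $O(\tau^{1/(1-\alpha)})$ in time $\tau$. If also $\theta\in C^\beta$, the increments of $M$ are surely $O(\tau^{1/2})$. On the other hand, a martingale whose quadratic variation grows at a steady rate has Gaussian, hence unbounded, increments. So the dissipation must fluctuate at every scale.

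Let us describe what was known. If the sum $\alpha+2\beta$ of the regularity exponents exceeds one, the commutator estimate of Constantin, E, and Titi \cite{CET} rules out anomalous dissipation (Eyink \cite{Ey}; Drivas, Elgindi, Iyer, and Jeong \cite{DEIJ}). If the sum is less than one, Colombo, Crippa, and Sorella \cite{CCS} constructed examples of anomalous dissipation with uniform bounds in $L^q_tC^\alpha_x\times L^p_tC^\beta_x$, where $1/q+2/p=1$ and $q\ge2$. Other constructions can be found in \cite{AV}, \cite{EL}, \cite{HR}, and \cite{FM}. The case of equality is the one predicted by the theory and, as far as we know, it has remained open. There the commutator estimate only shows that the flux to small scales is bounded (compare \cite{CCFS}).

De Rosa and Isett \cite{DI} and De Rosa, Drivas, Inversi, and Isett \cite{DDII} deduced intermittency from the assumption that the dissipation is concentrated on a set of lower dimension. No concentration is assumed here. For the white-in-time velocities of Kraichnan's model, anomalous exponents were computed perturbatively in \cite{GK}, and the sharp second-order regularity was obtained in \cite{DGP}. Those arguments use closed equations for correlation functions, which are not available in our setting.

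The scale-by-scale form of the proof of Theorem~\ref{power} echoes the work of Freidlin and Koralov \cite{FK} on small perturbations of elliptic operators that degenerate on the boundary. They exploit the asymptotic self-similarity of the problem to pass to a model problem free of the small parameter. A uniform lower bound on a hitting density then gives a fixed gain at each step of the logarithm of the scale, and the gains accumulate into a power law. In our case the model problem is the heat equation in the variable $\theta$, and the lower bound is the positivity of its kernel.

We use three known ideas. The representation (\ref{sde}) of the dissipation goes back to \cite{BGK} and \cite{DE}. The role of the dissipation as a negative diffusivity for the distribution of $\theta$ is familiar from \cite{SY}. The summation of a fixed non-uniformity over scales appears in Bourgain's work on harmonic measure \cite{Bo}.

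The results are formulated in Section~\ref{form}. The process (\ref{sde}) is studied in Section~\ref{proc}, and the theorems are proved in Section~\ref{proofs}. Section~\ref{rem} deals with sharpness, active scalars, and the limitations of the method.

\section{Oscillations and structure functions. Formulation of the main results}\label{form}

Fix a smooth probability density $\varphi$ supported in the unit ball. Put $\varphi_r(x)=r^{-d}\varphi(x/r)$ and $w_r=w*\varphi_r$, the convolution being in $x$. Define the local oscillation
\[
\osc_rw(t,x)=\operatorname*{ess\,sup}_{y,y'\in B(x,r)}|w(t,y)-w(t,y')|.
\]
At high orders, oscillations are controlled by structure functions. This is a form of Morrey's inequality.

\begin{lemma}\label{morrey}
Let $0<\lambda<1$ and $d/\lambda<p<\infty$. If $S_p(w,r)\le\Lambda r^\lambda$ for all $r>0$, then $\|\osc_rw\|_{L^p(Q)}\le C\Lambda r^\lambda$ for all $r>0$.
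\end{lemma}
\proof
Let $V_\rho(t,x)$ be the average of $|w(t,x+h)-w(t,x)|^p$ over $|h|\le2\rho$. Then $\int_QV_\rho\le C\Lambda^p\rho^{\lambda p}$. Suppose that $\mu,\mu'$ are probability densities supported in $B(y,\rho)$ and bounded by $C\rho^{-d}$. By Jensen's inequality,
\[
\Big|\int w\mu\,dx-\int w\mu'dx\Big|^p\le C\rho^{-d}\int_{B(y,\rho)}V_\rho\,dx.
\]
Put $\rho_k=2^{-k}r$. For $y,y'\in B(x,r)$, we apply this to $w_{\rho_k}(y)-w_{\rho_{k+1}}(y)$, $k\ge0$. We also apply it, with the ball $B(x,2r)$, to $w_r(y)-w_r(y')$. Since $w_{\rho_k}\to w$ almost everywhere,
\[
\osc_rw(t,x)\le C\sum_{k\ge-1}\Big(\rho_k^{-d}\int_{B(x,2r)}V_{\rho_k}(t,y)dy\Big)^{1/p}.
\]
The $L^p(Q)$ norm of the $k$-th term is at most $C\Lambda r^\lambda2^{-k(\lambda-d/p)}$, which is summable.
\qed
\medskip

The first theorem concerns the equation without diffusion,
\begin{equation}\label{te}
\partial_t\theta+\dv(u\theta)=f.
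\end{equation}
Bounded weak solutions are taken to be weakly continuous on $[0,T]$. No sign condition on the dissipation is assumed.

\begin{theorem}\label{inviscid}
Let $u\in L^1(Q)$ be divergence free, let $f$ be bounded, and let $\theta$ be a bounded weak solution of (\ref{te}). Suppose that, for some sequence $r_n\downarrow0$, the functions
\[
a_n=r_n^{-\alpha}\osc_{r_n}u,\qquad b_n=r_n^{-\beta}\osc_{r_n}\theta
\]
are bounded in $L^1(Q)$, and the products $a_nb_n^2$ are uniformly integrable. Then
\[
\partial_tF(\theta)+\dv(uF(\theta))=F'(\theta)f
\]
for every $F\in C^2(\mathbb{R})$. Moreover, $\|\theta(t)\|_2^2=\|\theta(0)\|_2^2+2\int_0^t\int_{\T^d}f\theta$ for all $t\in[0,T]$.
\end{theorem}

\noindent{\bf Remark.} The assumptions hold if $u\in L^q_tC^\alpha_x$ and $\theta\in L^p_tC^\beta_x$ with $1/q+2/p\le1$. Indeed, $a_nb_n^2$ is then dominated by the integrable function $2\|u(t)\|_{C^\alpha}\|\theta(t)\|^2_{C^\beta}$. Applying the theorem to the difference of two solutions, we see that the Cauchy problem has at most one bounded solution in this class.
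\medskip

The second theorem says that the Obukhov--Corrsin scaling excludes anomalous dissipation.

\begin{theorem}\label{viscous}
Assume (a)--(c), and let $u^\kappa$ be bounded in $L^q(Q)$ for some $1<q\le\infty$. Suppose that one of the following conditions holds uniformly in $\kappa$.

(i) $u^\kappa$ is bounded in $L^q_tC^\alpha_x$ and $\theta^\kappa$ is bounded in $L^p_tC^\beta_x$, where $1/q+2/p\le1$.

(ii) $S_q(u^\kappa,r)\le Cr^\alpha$ and $S_p(\theta^\kappa,r)\le Cr^\beta$ for all $r\ge\ell_\kappa$, where $q>d/\alpha$, $p>d/\beta$, and $\ell_\kappa\to0$ as $\kappa\downarrow0$.

\noindent Then $\lim_{\kappa\downarrow0}\kappa\int_Q|\nabla\theta^\kappa|^2=0$.
\end{theorem}

For example, if $d=3$ and the dissipation is anomalous, the velocity and the scalar cannot both obey Kolmogorov's scaling at any order greater than nine.

The third theorem gives a power law and reaches lower orders. The scaling is now assumed only for exponents with $1/q+2/p=1$, such as $p=q=3$. At this order it amounts to a bound on the absolute value of the flux in Yaglom's law \cite{Ya}. We normalize the problem by taking $T=2$ and $|\theta|\le1$.

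\begin{theorem}\label{power}
Let $1<q\le\infty$, $1/q+2/p=1$, $\Lambda\ge1$, and $\varepsilon>0$. There is $\gamma=\gamma(\alpha,q,\Lambda,\varepsilon)>0$, and for each $\sigma>1$ there are $c>0$ and $r_0\in(0,1)$, depending only on $d,\alpha,q,\Lambda,\varepsilon,\sigma$, with the following property.

Let $u\in C(\overline Q)$ be divergence free, and let $\theta\in C^{1,2}(\overline Q)$ solve (\ref{ade}), with $|\theta|\le1$, $|f|\le\Lambda$, and
\[
2\kappa\int_1^2\int_{\T^d}|\nabla\theta|^2dxdt\ge\varepsilon.
\]
Let $\kappa^{1/(1+\alpha)}\le r\le r_0$, and assume that
\begin{equation}\label{hyp}
\|\osc_\rho u\|_{L^q(Q)}\le\Lambda\rho^\alpha,\qquad\|\osc_\rho\theta\|_{L^p(Q)}\le\Lambda\rho^\beta\qquad\text{for all }\rho\ge r.
\end{equation}
Then
\begin{equation}\label{concl}
\Big(1+\frac{S_{\sigma q}(u,r)}{r^\alpha}\Big)\Big(\frac{S_{\sigma p}(\theta,r)}{r^\beta}\Big)^2\ge c\,r^{-\gamma(1-1/\sigma)}.
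\end{equation}
\end{theorem}

\noindent{\bf Remark.} Take $\alpha=\beta=1/3$ and $p=q=3$. Suppose that, for some $m>3$, the quantities $S_m(u,r)^m$ and $S_m(\theta,r)^m$ behave as $r^{\zeta^u_m+o(1)}$ and $r^{\zeta^\theta_m+o(1)}$ when first $\kappa$ and then $r$ tend to zero. Then (\ref{concl}) gives
\[
\min(\zeta_m^u,m/3)+2\zeta_m^\theta\le m-\gamma(m-3).
\]
If instead $q=\infty$ and $p=2$, so that the velocity is not intermittent, the whole anomaly is carried by the scalar:
\[
S_m(\theta,r)/S_2(\theta,r)\ge c'r^{-\gamma(1/2-1/m)}\qquad\text{for every }m>2.
\]

\section{The process in the self-similar range of scales}\label{proc}

In this section the assumptions of Theorem~\ref{power} are in force. Since $v$ is bounded, equation (\ref{sde}) has a unique strong solution, and it is a Markov process \cite{Ve}. We take $X_0$ uniformly distributed and independent of $W$, and denote by $\F_s$ the completed filtration generated by $X_0$ and $W$.

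Each $X_s$ is uniformly distributed on the torus. This is classical for smooth divergence-free drifts, and extends to $v$ by mollification and Girsanov's formula. Therefore, for every nonnegative function $F$,
\begin{equation}\label{unif}
\E\int_0^2F(s,X_s)ds=\int_QF.
\end{equation}
Since $\partial_s\vartheta+v\cdot\nabla\vartheta+\kappa\Delta\vartheta=-\tilde f$, the It\^o formula shows that $M$ is a bounded continuous martingale with quadratic variation $A$. Put $\chi=\E A([0,1])$. By (\ref{unif}) and the energy identity,
\begin{equation}\label{chi}
\varepsilon\le\chi\le1+2\Lambda\le3\Lambda.
\end{equation}

Let $\D_n$ be the partition of $[0,1]$ into $2^n$ equal intervals. For $I=[s_0,s_0+\tau]\in\D_n$, where $\tau=2^{-n}$, write
\[
I^+=[s_0+\tau,s_0+2\tau],\qquad\tilde I=I\cup I^+\subset[0,2].
\]
Put $N=\lfloor\beta\log_2(1/r)\rfloor$. We call the integer powers of two dyadic radii. For $1\le n\le N$, let $\rho_n$ be the smallest dyadic radius that is not less than $2^{-n/(2\beta)}$. Then $\sqrt r\le\rho_n\le2^{-n}$.

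For $I\in\D_n$, let $R_I$ be the smallest dyadic radius $\rho\ge\rho_n$ such that
\begin{equation}\label{radius}
\int_{\tilde I}\osc_\rho v(s,X_s)ds\le\rho/2.
\end{equation}
It exists because $v$ is bounded. Define
\[
w_I^2=\frac1\tau\int_{I^+}\big(\osc_{R_I}\vartheta(s,X_s)\big)^2ds,\qquad B_I=2\big(2\E(w_I^2|\F_{s_0})\big)^{1/2}+8\Lambda\tau.
\]
The next lemma shows that $B_I$, which is known at the beginning of $I$, bounds the increments of $M$ with overwhelming probability.

\begin{lemma}\label{range}
There is $n_0=n_0(d)\ge1$ such that, for $n_0\le n\le N$ and $I\in\D_n$,
\[
\PP\Big(\sup_{s\in I}|M_s-M_{s_0}|>B_I\,\Big|\,\F_{s_0}\Big)\le2^{-n}.
\]
\end{lemma}
\proof
We condition on $\F_{s_0}$. By the Markov property, this amounts to starting the process from a fixed point at time $s_0$. Let $\mathcal E$ be the event that $\sqrt{2\kappa}|W_s-W_{s_0}|\le\rho_n/8$ for all $s\in\tilde I$. We have $\kappa\le r^{1+\alpha}\le\rho_n^{2+2\alpha}$ and $\tau\le\rho_n^{1-\alpha}$. Hence $\rho_n^2/(\kappa\tau)\ge\rho_n^{-1-\alpha}\ge2^n$, and
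\[
\PP(\mathcal E^c)\le2d\exp\big(-2^n/(512d)\big)\le\tau^2
\]
if $n_0$ is large enough.

Since $\PP(\mathcal E)\ge1/2$, there is a realization $\bar X$ of the process that belongs to $\mathcal E$ and for which the value $\bar w$ of $w_I$ satisfies $\bar w^2\le2\E w_I^2$. Fix this realization, and let $\bar R$ be the corresponding value of $R_I$. Choose $s'\in I^+$ with $\osc_{\bar R}\vartheta(s',\bar X_{s'})\le\bar w$.

Consider any realization $X$ in $\mathcal E$. Up to the first time in $\tilde I$ when $|X_s-\bar X_s|=\bar R$, formulas (\ref{sde}) and (\ref{radius}) give
\[
|X_s-\bar X_s|\le\int_{\tilde I}\osc_{\bar R}v(t,\bar X_t)dt+\frac{\rho_n}4\le\frac{3\bar R}4.
\]
So there is no such time, and $|\vartheta(s',X_{s'})-\vartheta(s',\bar X_{s'})|\le\bar w$ on $\mathcal E$. Off $\mathcal E$, this difference is at most $2$. Thus there is a constant $m$ such that
\[
|M_{s'}-m|\le\bar w+2\Lambda\tau+2\cdot\mathbf 1_{\mathcal E^c}.
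\]
Taking conditional expectations, we obtain
\[
|M_s-m|\le\bar w+2\Lambda\tau+2\PP(\mathcal E^c|\F_s),\qquad s\in I.
\]
By Doob's inequality, $\sup_s\PP(\mathcal E^c|\F_s)\le\tau$ outside an event of probability at most $\tau$. Outside this event, $|M_s-M_{s_0}|\le2\bar w+8\Lambda\tau\le B_I$ for all $s\in I$.
\qed
\medskip

The scaling assumption (\ref{hyp}) enters through the following estimate.

\begin{lemma}\label{sum}
There is $C_1=C(\alpha,q)\Lambda^3$ such that $\sum_{n=1}^N\sum_{I\in\D_n}\E B_I^2\le C_1N$.
\end{lemma}
\proof
Since $\E B_I^2\le16\E w_I^2+128\Lambda^2\tau^2$, it suffices to prove the bound with $w_I$ in place of $B_I$. Put
\[
\xi_\rho(s)=\rho^{-1}\osc_\rho v(s,X_s),\qquad\omega_\rho(s)=\osc_\rho\vartheta(s,X_s).
\]
Let $\xi_\rho^*(s)$ be the supremum of the averages of $\xi_\rho$ over subintervals of $[0,2]$ that contain $s$.

Suppose that $I\in\D_n$ and $R_I=\rho>\rho_n$. Then (\ref{radius}) fails for $\rho/2$. Hence $\int_{\tilde I}\xi_\rho\,ds>1/4$, and $\xi_\rho^*\ge2^n/8$ on $I^+$. The intervals $I^+$, $I\in\D_n$, do not overlap. Therefore
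\[
\sum_{I\in\D_n}w_I^2\le2^n\int_0^2\omega_{\rho_n}^2ds+\sum_{\rho>\rho_N}\int_0^22^n\mathbf 1_{\{2^n\le8\xi_\rho^*\}}\omega_\rho^2\,ds,
\]
where $\rho$ runs over dyadic radii. By (\ref{unif}) and (\ref{hyp}), the expectation of the first term is at most $2^n\cdot2\Lambda^2\rho_n^{2\beta}\le4\Lambda^2$. Summing over $n$, and using $\sum_n2^n\mathbf 1_{\{2^n\le8\xi\}}\le16\xi$, we get
\[
\sum_{n=1}^N\sum_{I\in\D_n}\E w_I^2\le4\Lambda^2N+16\sum_{\rho>\rho_N}\E\int_0^2\xi_\rho^*\omega_\rho^2\,ds.
\]
We use H\"older's inequality, the Hardy--Littlewood maximal inequality in the variable $s$ (here $q>1$ is needed), and (\ref{unif}). They give
\[
\E\int_0^2\xi_\rho^*\omega_\rho^2\,ds\le C(q)\rho^{-1}\|\osc_\rho u\|_{L^q(Q)}\|\osc_\rho\theta\|_{L^p(Q)}^2.
\]
There are at most $N/(2\beta)$ dyadic radii in $(\rho_N,1]$, and each contributes at most $C(q)\Lambda^3$. For $\rho>1$, the bound $|\theta|\le1$ shows that the contribution is at most $8C(q)\Lambda\rho^{\alpha-1}$. These terms form a convergent geometric series.
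\qed
\medskip

The non-uniformity of the dissipation along the trajectories is measured by
\[
H_n=\E\sum_{I\in\D_n}A(I)\ln\big(2^nA(I)\big).
\]
We now show that, on average, each step in $n$ adds a fixed amount to $H_n$. Let $Z$ be a standard normal variable, and put
\[
K=16C_1/\varepsilon,\qquad\eta=\PP(Z>\sqrt{2K}).
\]
Choose $n_1\ge n_0$ with $2^{-n_1}\le\eta$.

\begin{lemma}\label{entropy}
If $N\ge2n_1$, then $H_n\ge\eta\varepsilon N/216-1$ for all $n\ge N$.
\end{lemma}
\proof
For $I\in\D_n$, let $I'$ and $I''$ be its first and second halves. Put $x=A(I')$ and $y=A(I'')$. Then $H_{n+1}-H_n=\sum_{I\in\D_n}\E\Phi_I$, where
\begin{equation}\label{pinsker}
\Phi_I=x\ln\frac{2x}{x+y}+y\ln\frac{2y}{x+y}\ge\frac{(x-y)^2}{2(x+y)}
\end{equation}
by Pinsker's inequality. (We set $\Phi_I=0$ if $x=y=0$.) In particular, $H_n$ is nondecreasing, and $H_n\ge H_0\ge-1$.

Let $n_1\le n<N$, and let $s_0$ be the left endpoint of $I''$. Both $x$ and $B=B_{I''}>0$ are $\F_{s_0}$-measurable. By the Dambis--Dubins--Schwarz theorem, on a possibly enlarged probability space,
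\[
M_s-M_{s_0}=\widetilde W\big(A([s_0,s])\big),\qquad s\in I'',
\]
where $\widetilde W$ is a Wiener process independent of $\F_{s_0}$.

Suppose that $B^2\le Kx$. The event $|\widetilde W(x/2)|>\sqrt{Kx}$ has conditional probability $2\eta$ given $\F_{s_0}$. On this event, either $y<x/2$ or $\sup_{s\in I''}|M_s-M_{s_0}|>B$. By Lemma~\ref{range}, the second possibility has conditional probability at most $\eta$. Hence
\begin{equation}\label{gain}
\PP(y<x/2\,|\,\F_{s_0})\ge\eta\qquad\text{on the event }\{B^2\le Kx\}.
\end{equation}
If $y<x/2$, then $\Phi_I\ge x/12$ by (\ref{pinsker}). So, whether or not $B^2\le Kx$,
\[
x\le\frac{12}\eta\E(\Phi_I|\F_{s_0})+\frac{B^2}K.
\]
If $y>3x$, then $\Phi_I\ge y/6$ by (\ref{pinsker}). Thus always $x+y\le4x+6\Phi_I$, and
\[
\E A(I)\le\frac{54}\eta\E\Phi_I+\frac4K\E B_{I''}^2.
\]
We sum this inequality over $I\in\D_n$ and over $n_1\le n<N$. By (\ref{chi}) and Lemma~\ref{sum},
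\[
\frac{\varepsilon N}2\le\frac{54}\eta(H_N+1)+\frac{4C_1N}K=\frac{54}\eta(H_N+1)+\frac{\varepsilon N}4.
\]
This proves the statement for $n=N$. For $n>N$, it follows by monotonicity.
\qed
\medskip

It remains to relate the dissipation to the structure functions. For $\sigma>1$, define
\[
\mathcal Z_n=\Big(\E\sum_{I\in\D_n}2^{-n}\big(2^nA(I)\big)^\sigma\Big)^{1/\sigma}.
\]
Denote the left-hand side of (\ref{concl}) by $\mathcal K$.

\begin{lemma}\label{yaglom}
If $n=\lceil2\beta\log_2(1/r)\rceil$, then $\mathcal Z_n\le C(\mathcal K+\Lambda)$, where $C=C(d,\sigma)$.
\end{lemma}
\proof
Let $U_s=(\vartheta-\vartheta_r)(s,X_s)$. By the It\^o formula, $dU_s=\Gamma(s,X_s)ds+d\widetilde M_s$. Here $\widetilde M$ is a martingale with quadratic variation
\[
\widetilde A(I)=2\kappa\int_I|\nabla(\vartheta-\vartheta_r)|^2(s,X_s)ds,
\]
and $\Gamma=\tilde f_r-\tilde f+\dv(v\vartheta)_r-v\cdot\nabla\vartheta_r$. Since $\dv v=0$,
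\begin{equation}\label{comm}
\big(\dv(v\vartheta)_r-v\cdot\nabla\vartheta_r\big)(x)=\int\nabla\varphi_r(h)\cdot\big(v(x-h)-v(x)\big)\big(\vartheta(x-h)-\vartheta(x)\big)dh.
\end{equation}

Fix $I=[s_0,s_0+\tau]\in\D_n$, and let $\varsigma$ be a stopping time with values in $I$. Apply the It\^o formula to $U^2$ between $\varsigma$ and $s'\in I^+$, discard the term $-U_\varsigma^2$, and average over $s'$. We obtain
\[
\E\big(\widetilde A([\varsigma,s_0+\tau])\,|\,\F_\varsigma\big)\le\E(Y_I|\F_\varsigma),
\]
where
\[
Y_I=\frac1\tau\int_{I^+}U_s^2ds+2\int_{\tilde I}|U_s\Gamma(s,X_s)|ds.
\]
We now follow the standard argument of Garsia and Neveu. Take $\varsigma$ to be the first time when $\widetilde A([s_0,s])$ reaches $\lambda>0$, or $s_0+\tau$ if there is no such time in $I$. Then
\[
\E(\widetilde A(I)-\lambda)_+\le\E\big(Y_I;\widetilde A(I)\ge\lambda\big).
\]
Integration against $\sigma(\sigma-1)\lambda^{\sigma-2}d\lambda$ gives $\E\widetilde A(I)^\sigma\le\sigma\E\big(Y_I\widetilde A(I)^{\sigma-1}\big)$. Since $\widetilde A(I)$ is bounded, H\"older's inequality yields $\E\widetilde A(I)^\sigma\le\sigma^\sigma\E Y_I^\sigma$.

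Note that $A(I)\le2\widetilde A(I)+4\kappa\int_I|\nabla\vartheta_r|^2(s,X_s)ds$. By Jensen's inequality and (\ref{unif}),
\[
\mathcal Z_n\le C\Big(\tau^{-1}\|\vartheta-\vartheta_r\|_{2\sigma}^2+\|(\vartheta-\vartheta_r)\Gamma\|_\sigma+\kappa\|\nabla\vartheta_r\|_{2\sigma}^2\Big),
\]
the norms being taken over $Q$. Write $S=S_{\sigma p}(\theta,r)$. We have $\|\vartheta-\vartheta_r\|_{\sigma p}\le S$ and $\|\nabla\vartheta_r\|_{\sigma p}\le CS/r$. Moreover, $p\ge2$, $\tau\ge r^{2\beta}/2$, and $\kappa r^{-2}\le r^{-2\beta}$. So the first and third terms are at most $Cr^{-2\beta}S^2$. By (\ref{comm}) and H\"older's inequality, the second term is at most $Cr^{-1}S_{\sigma q}(u,r)S^2+C\Lambda$. Since $r^{-1}=r^{-\alpha}r^{-2\beta}$, the lemma follows.
\qed

\section{Proofs of the main results}\label{proofs}

\noindent{\it Proof of Theorem~\ref{power}.} Choose $r_0$ so small that $N\ge2n_1$ and $\eta\varepsilon N\ge216$ for $r\le r_0$. Let $n\ge N$ be as in Lemma~\ref{yaglom}. By Lemma~\ref{entropy}, $H_n\ge0$. Apply Jensen's inequality to the probability measure $\chi^{-1}A(I)d\PP$ on pairs consisting of a realization and an interval $I\in\D_n$. Using (\ref{chi}), we get
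\[
\mathcal Z_n^\sigma=\E\sum_{I\in\D_n}A(I)\big(2^nA(I)\big)^{\sigma-1}\ge\chi\,e^{(\sigma-1)H_n/\chi}\ge\varepsilon\,e^{(\sigma-1)H_n/(3\Lambda)}.
\]
Since $N\ge\beta\ln(1/r)-1$, Lemma~\ref{entropy} gives
\begin{equation}\label{gamma}
\mathcal Z_n\ge c\,r^{-\gamma(1-1/\sigma)},\qquad\gamma=\frac{\eta\varepsilon\beta}{648\Lambda}.
\end{equation}
We combine this with Lemma~\ref{yaglom} and decrease $r_0$ to absorb the term $C\Lambda$. This proves (\ref{concl}).
\qed
\medskip

In the next proof there is no martingale at our disposal. Estimate (\ref{gain}) is replaced by a test function that solves the heat equation in the variable $\theta$.
\medskip

\noindent{\it Proof of Theorem~\ref{inviscid}.} We first introduce the local dissipation, as in \cite{DR}. Put
\[
J_r=(u\theta)_r-u_r\theta_r,\qquad D_r=-J_r\cdot\nabla\theta_r.
\]
Then $\partial_t\theta_r+u_r\cdot\nabla\theta_r=f_r-\dv J_r$. The vector $J_r(t,x)$ is the covariance of $u$ and $\theta$ with respect to a probability measure on $B(x,r)$. So $|J_r|\le\osc_ru\,\osc_r\theta$. Also, $|\nabla\theta_r|\le Cr^{-1}\osc_r\theta$. Hence $J_{r_n}\to0$ in $L^1(Q)$, and $|D_{r_n}|\le Ca_nb_n^2$. By the Dunford--Pettis theorem, a subsequence of $D_{r_n}$ converges weakly in $L^1(Q)$ to a function $D$.

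Let $G(t,y)$ be of class $C^{1,2}$. Let $\psi(t,x)$ be absolutely continuous in $t$, with $\psi$ and $\nabla\psi$ bounded and $\partial_t\psi\in L^1_tL^\infty_x$. Multiply the equation for $\theta_r$ by $\psi\,G_y(t,\theta_r)$, integrate by parts, and pass to the limit along the subsequence. We obtain, for all $0\le t_0<t_1\le T$,
\begin{equation}\label{balance}
\int_{\T^d}\psi G\,dx\,\Big|_{t_0}^{t_1}=\int_{t_0}^{t_1}\!\!\int_{\T^d}\Big(G(\partial_t\psi+u\cdot\nabla\psi)+\psi\,(G_t+G_yf-G_{yy}D)\Big)dxdt,
\end{equation}
where $G$ and its derivatives are evaluated at $(t,\theta(t,x))$. The passage to the limit in the last term is justified by Egorov's theorem, since $G_{yy}(t,\theta_r)$ converges boundedly almost everywhere and the $D_{r_n}$ are uniformly integrable. In the boundary terms we use that $\theta_r(t)\to\theta(t)$ in $L^1(\T^d)$ for every $t$.

Both assertions of the theorem follow from (\ref{balance}) if $D=0$. Suppose that $D\ne0$. Time reversal, with $u$ and $f$ replaced by $-u$ and $-f$, changes the sign of $D$. So we may assume that the set $\{D>\varepsilon\}$ has measure $m>0$ for some $\varepsilon>0$. Fix $K\ge1$ such that $\|a_n\|_1+\|b_n\|_1\le Km/2$ for all $n$.

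Next we choose a point at which to rescale the solution. Put $r=r_n$ and $\tau=r^{2\beta}/(4K)$. For $(t_0,x_0)\in(0,T-\tau)\times\T^d$, let $z(t)$ solve $\dot z=u_r(t,z)$, $z(t_0)=x_0$. Define
\begin{align*}
\bar a_n(t_0,x_0)&=\frac1\tau\int_{t_0}^{t_0+\tau}a_n(t,z(t))dt,\\
e_n(t_0,x_0)&=\frac1{\tau r^d}\int_{t_0}^{t_0+\tau}\int_{B(z(t),r)}|D(t,x)-D(t_0,x_0)|dxdt.
\end{align*}
The flow of $u_r$ preserves volume, so $\|\bar a_n\|_1\le\|a_n\|_1$. We claim that $\|e_n\|_1\to0$. If $D$ is Lipschitz, this holds because the integral of $\sup_{t_0\le t\le t_0+\tau}|z(t)-x_0|$ over $(t_0,x_0)$ is at most $\tau\|u\|_{L^1(Q)}$. In general, replacing $D$ by $D'$ changes $\|e_n\|_1$ by at most $C\|D-D'\|_1$, again by the preservation of volume. The claim follows by density.

By Chebyshev's inequality, for large $n$ the set where $D>\varepsilon$, $\bar a_n\le K$, and $b_n\le K$ has measure at least $m/4$. So we can choose $(t_0,x_0)$, depending on $n$, such that
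\begin{equation}\label{point}
D_0:=D(t_0,x_0)>\varepsilon,\qquad\bar a_n(t_0,x_0)\le K,\qquad b_n(t_0,x_0)\le K,\qquad e_n(t_0,x_0)\to0.
\end{equation}

We now choose the test functions on $[t_0,t_1]$, where $t_1=t_0+\tau$. Let $\phi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$. Put
\[
\mu(t)=\int_{t_0}^t\osc_ru(s,z(s))ds,\qquad\psi(t,x)=\phi\Big(\frac{|x-z(t)|+\mu(t)}r\Big).
\]
By (\ref{point}), $\mu(t)\le K\tau r^\alpha=r/4$. Thus $\psi(t,\cdot)$ equals $1$ on $B(z(t),r/4)$ and vanishes outside $B(z(t),r)$. Almost everywhere in the latter ball, $|u(t,x)-\dot z(t)|\le\dot\mu(t)$. Therefore
\begin{equation}\label{cone}
\partial_t\psi+u\cdot\nabla\psi\le0.
\end{equation}

Let $g(s,y)$ be the bounded solution of $g_s=g_{yy}$ with a fixed smooth initial function that takes values in $[0,1]$, vanishes on $[-K,K]$, and equals $1$ outside $[-K-1,K+1]$. The derivatives $g_y$ and $g_{yy}$ are bounded. By the positivity of the heat kernel, there is $c_0>0$ such that $g(s,y)\ge c_0$ for all $y\in\mathbb{R}$ and $s\ge\varepsilon/(4K)$. Put
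\[
G(t,y)=g\Big(\frac{D_0(t-t_0)}{r^{2\beta}},\frac{y-\theta_r(t_0,x_0)}{r^\beta}\Big).
\]
Then $G\ge0$, $G_t=D_0G_{yy}$, $|G_y|\le Cr^{-\beta}$, and $|G_{yy}|\le Cr^{-2\beta}$, with $C$ independent of $n$.

Since $b_n(t_0,x_0)\le K$, we have $G(t_0,\theta(t_0,x))=0$ almost everywhere in $B(x_0,r)$. Since $D_0>\varepsilon$, we have $G(t_1,\cdot)\ge c_0$. Hence (\ref{balance}) and (\ref{cone}) give
\[
c_0|B(0,r/4)|\le C\tau r^d\big(r^{-\beta}\|f\|_\infty+r^{-2\beta}e_n(t_0,x_0)\big)\le Cr^d\big(r^\beta\|f\|_\infty+e_n(t_0,x_0)\big).
\]
Dividing by $r^d$ and letting $n\to\infty$, we arrive at a contradiction.
\qed
\medskip

\noindent{\it Proof of Theorem~\ref{viscous}.} It is enough to show that every sequence $\kappa\downarrow0$ has a subsequence along which the dissipation tends to zero. We may assume that $u^\kappa\to u$ weakly in $L^{\min(q,2)}(Q)$.

For each smooth $\psi$, the functions $t\mapsto\int\theta^\kappa(t)\psi\,dx$ are equicontinuous, by (\ref{ade}) and because $q>1$. So, along a subsequence, $\theta^\kappa(t)\to\theta(t)$ weakly in $L^2(\T^d)$ for every $t\in[0,T]$. The limit is bounded and weakly continuous, with $\theta(0)=\theta_0$. For each $r$, the mollifications $\theta^\kappa_r$ converge to $\theta_r$ pointwise and boundedly. Under either (i) or (ii),
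\[
\limsup_{\kappa\downarrow0}\|\theta^\kappa-\theta^\kappa_r\|_{L^1(Q)}\le Cr^\beta.
\]
Hence $\theta^\kappa\to\theta$ in $L^m(Q)$ for every $m<\infty$, and $\theta$ solves (\ref{te}).

The bounds in (i) and (ii) pass to the limit by weak lower semicontinuity. In case (i), Theorem~\ref{inviscid} applies by the remark that follows it. In case (ii), we may take $p$ and $q$ finite. By Lemma~\ref{morrey}, $a_n$ is bounded in $L^q(Q)$ and $b_n$ in $L^p(Q)$. Since $1/q+2/p<(\alpha+2\beta)/d<1$, the products $a_nb_n^2$ are uniformly integrable, and Theorem~\ref{inviscid} applies again.

Finally, by (\ref{energy}) and the weak lower semicontinuity of the norm,
\[
\limsup_{\kappa\downarrow0}2\kappa\int_Q|\nabla\theta^\kappa|^2\le\|\theta_0\|_2^2+2\int_Qf\theta-\|\theta(T)\|_2^2=0.\qquad\qed
\]

\section{Remarks and generalizations}\label{rem}

The exponents in Theorem~\ref{viscous}(i) cannot be lowered when $1/q+2/p=1$ and $q\ge2$, in view of \cite{CCS}. Together with that paper, the theorem shows that, for these $p$ and $q$, anomalous dissipation is possible exactly when $\alpha+2\beta$ is strictly less than one.

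Uniform integrability in Theorem~\ref{inviscid} cannot be replaced by boundedness in $L^1$. We use the construction of Alberti, Crippa, and Mazzucato \cite{ACM}, in the form given in \cite{BDL}. It provides smooth divergence-free fields $v_n$ on $[0,1]\times\T^2$ and uniformly bounded scalars $\rho_n$ transported by them. They satisfy $\rho_n(1)=\rho_{n+1}(0)$ and, uniformly in time,
\[
\|v_n\|_{C^\alpha}\le C5^{(\alpha-1)n},\quad\|\rho_n\|_2=1,\quad\|\nabla\rho_n\|_\infty\le C5^n,\quad\|\rho_n\|_{H^{-1}}\le C5^{-n}.
\]
Run the $n$-th stage in time $5^{-2\beta n}$, and put $u=0$, $\theta=0$ after all the stages are completed. Then $u\in L^\infty_tC^\alpha_x$, and $\theta$ is a weak solution that loses all its energy. At the same time,
\[
\|\osc_r\theta\|_{L^2(Q)}^2\le C\sum_n5^{-2\beta n}\min(1,5^nr)^2\le Cr^{2\beta}.
\]
In particular, condition (\ref{hyp}) with $q=\infty$ and $p=2$ is compatible with a loss of energy in equation (\ref{te}).

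Since the velocity is arbitrary, the results apply to active scalars. Consider the surface quasi-geostrophic equation, where $d=2$ and $u=\nabla^\perp(-\Delta)^{-1/2}\theta$. The Riesz transforms commute with shifts and are bounded in $L^p$ for $1<p<\infty$. So $S_p(u,r)\le CS_p(\theta,r)$. Suppose that $S_p(\theta,r)\le Cr^{1/3}$ for one $p>6$. By Lemma~\ref{morrey} and Theorem~\ref{inviscid}, such a bounded weak solution of the unforced inviscid equation conserves $\int F(\theta)dx$ for every $F\in C^2$. By Theorem~\ref{viscous}, if the same bound holds uniformly for the diffusive approximations, there is no anomalous dissipation. Thus a dissipative cascade in this nonlinear equation cann	ot have Kolmogorov's scaling at any order above six.

Theorem~\ref{power} holds for random fields $u$, $\theta$, $f$ if all the norms and the dissipation include the average over the ensemble, and the bounds $|\theta|\le1$, $|f|\le\Lambda$ hold almost surely. One includes the realization of the fields in $\F_0$ and repeats the same proof.

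We finish with the limitations of the results. We do not pr	ove that anomalous dissipation occurs in any given flow; we prove that it cannot occur together with the classical scaling. The exponent $\gamma$ in (\ref{gamma}) satisfies $\gamma\ge\exp(-C(\alpha,q)\Lambda^3/\varepsilon)$, which is very small, and we make no claim that this bound is optimal. At orders below the thresholds in Theorem~\ref{viscous}(ii), our assumptions involve oscillations, and we do not know whether structure functions would suffice there. The argument does not apply to the kinetic energy in the Euler equations, since the pressure prevents the velocity from being a transported scalar.

\end{document}
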